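\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\NN{\mathcal N}
\def\one{\mathbf 1}
\def\Im{\operatorname{Im}}

\begin{document}
\title[Blow-up for defocusing subcritical equations]{Finite time blow-up for defocusing energy subcritical Schr\"odinger equations with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation on $\R^3$, for a uniformly elliptic, time independent metric with bounded derivatives. Smooth solutions of the cubic equation are known to be global for every such metric. We prove that this fails for every power larger than three, in particular in the whole energy subcritical range between the cubic and the quintic equations. The solutions which blow up have Schwartz initial data, arbitrarily small in $H^1$.
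\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

Let $g$ be a smooth Riemannian metric on $\R^3$ such that
\begin{equation}\label{H}
c\,{\rm Id}\le g(x)\le C\,{\rm Id},\qquad |\partial^\beta g(x)|\le C_\beta ,
\end{equation}
and consider the defocusing equation
\begin{equation}\label{NLS}
(i\partial_t+\Delta_g)u=F(u),\qquad u|_{t=0}=u_0,\qquad F(z)=|z|^{\alpha-1}z .
\end{equation}
Conservation of mass and energy bounds the $H^1$ norm of $u$, and the problem is energy subcritical when $\alpha<5$. For $\alpha\ge3$, each $u_0\in H^2$ has a unique maximal solution $u\in C([0,T^*[;H^2)$, whose $H^2$ norm tends to infinity at $T^*$ if $T^*$ is finite. The question is whether $T^*=\infty$.

For the flat metric this holds when $\alpha<5$ \cite{GV} and when $\alpha=5$ \cite{CKSTT1}. Global existence for all $\alpha<5$ is also known on the torus \cite{Bo} and on $S^3$ and $S^2\times S^1$ \cite{BGT2}. On a general compact manifold, Burq, G\'erard and Tzvetkov \cite{BGT1} proved Strichartz estimates with a loss of derivatives, which in dimension three give global existence for the cubic equation. Bouclet and Tzvetkov obtained two results for \eqref{NLS}. If $g$ is a non trapping long range perturbation of the flat metric, solutions are global for all subcritical nonlinearities \cite[Theorem 7]{BT}. Under \eqref{H} alone, they are global for $\alpha=3$ and data in $H^s$, $s>1$ \cite[Theorem 5]{BT}. Later work improved the bounds on the growth of Sobolev norms for the cubic equation on compact manifolds \cite{PTV,HQ}, but did not reach higher powers.

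In the other direction, blow-up for defocusing equations was found by Tao \cite{T3} for systems, and by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for the scalar equation in dimension at least five. See \cite{BCGS} for lower dimensions. All these examples are energy supercritical.

One might therefore expect the restriction to $\alpha=3$ to be a defect of the method. We show that it is not.

\begin{theorem}\label{thm1}
Let $\alpha>3$ and
\begin{equation}\label{srange}
\max\Big(1,\frac32-\frac2{\alpha-1}\Big)<s<\frac32-\frac1{\alpha-1}.
\end{equation}
There is a metric $g$ satisfying \eqref{H}, and Euclidean outside a half cylinder, with the following property. For every $\varepsilon>0$ there is $u_0\in\mathcal S(\R^3)$ with $\|u_0\|_{H^1}\le\varepsilon$ for which the solution of \eqref{NLS} has $T^*\le\varepsilon$. Moreover
$$
\int_0^{T^*}\|u(t)\|_{L^\infty}^{\alpha-1}dt=\infty,\qquad
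\limsup_{t\to T^*}\|u(t)\|_{H^{s'}}=\infty\quad\text{for all }s'>s .
$$
\end{theorem}

For $3<\alpha\le5$ the number $s$ may be taken as close to $1$ as we wish. The limited smoothness of $F$ at the origin plays no role, as the next statement shows. Its nonlinearity belongs to the class studied in \cite{BT}.

\begin{theorem}\label{thm2}
Theorem~\ref{thm1} also holds, with the same metric, for $F(z)=(1+|z|^2)^{\frac{\alpha-1}2}z$. The solution then belongs to every Sobolev space for $t<T^*$.
\end{theorem}

\begin{remark}
Our solutions concentrate at a sequence of points which tends to infinity. The construction uses an infinite amount of room. It says nothing about compact manifolds, or about metrics which are flat outside a ball.
\end{remark}

Here is the mechanism. A pulse of frequency $N$, with $H^s$ norm one, which focuses at scale $1/N$ undergoes a nonlinear change of relative size $N^{\kappa-1}$. Here $\kappa=(\alpha-1)(\frac32-s)-1$ lies in $]0,1[$. If the pulse can be refocused every $N^{-1+o(1)}$ units of time, these changes add up to a change of order one in time $N^{-\kappa+o(1)}$. If this change multiplies the frequency by a fixed factor and keeps the $H^s$ norm, the process can be repeated infinitely often in finite time. Conservation of energy requires $s\geq1$, and this is compatible with $\kappa>0$ exactly when $\alpha>3$.

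The accumulated effect is described by the Hamiltonian flow of a Strichartz norm. Such flows occur in dispersion management \cite{GT} and as the continuous resonant equation \cite{FGH}. We show that, with Fourier multipliers as controls, this flow has an exactly self-similar orbit for every $s>1$. As in \cite{CKSTT2}, new frequencies are created along rectangles.

The main difficulty is to refocus the pulse. Geodesics do not depend on the frequency, while the speed does. Lenses alone therefore cannot bring all frequencies to a point at the same time. We use interference to send each frequency along a path whose length is proportional to it. The metric is a chain of smooth optical elements, of total length $O(\log^6N)$, which reads the binary digits of the frequency and applies a delay for each digit. This part borrows amplitude amplification \cite{Gr,Lo} and linear combinations of unitaries \cite{CW} from quantum computing, and the arithmetic of the Talbot effect \cite{BK}. The idea of obtaining blow-up from a machine which passes energy to ever higher frequencies goes back to Tao \cite{T2}.

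Section 2 constructs the self-similar orbit. Section 3 treats the algebra of the interferometer, and Section 4 realizes it by a metric. The theorems are proved in Section 5.

{\bf Notation.} We fix $\alpha$ and $s$ as in \eqref{srange} and put
$$
r=\alpha-1,\qquad s_0=\frac32-\frac2r,\qquad s_1=\frac32-\frac1r,\qquad \kappa=r(s_1-s).
$$
We write $P=-\Delta_g$ and $U(t)=e^{-itP}$, and $\Delta$ is the flat Laplacian. Points of $\R^3$ are $x=(Y,z)\in\R^2\times\R$. Frequencies are $\xi=\lambda\omega$ with $\lambda>0$, $\omega\in S^2$. Positive constants $c,C$ may change from line to line.

\section{A self-similar orbit of the resonant equation}

In this section $\Gamma\subset S^2$ is a closed cap centered at $e_3$, smaller than a hemisphere. Its aperture is an absolute constant, determined in Section 4. Let $B\subset B'$ be two distinct small closed balls centered at $e_3$, inside the open cone over $\Gamma$. For a large number $K$ we set
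$$
\lambda_-=\tfrac12,\qquad\lambda_+=2K,\qquad
\Omega=\{\lambda\omega:\ \lambda_-\le\lambda\le\lambda_+,\ \omega\in\Gamma\}.
$$
Define
$$
\E a(t,x)=(2\pi)^{-3/2}\int e^{ix\cdot\xi-it|\xi|^2}a(\xi)\,d\xi,\qquad \NN(a)=\E^*F(\E a).
$$
For $a$ supported in a fixed bounded set,
\begin{equation}\label{ext}
\|\E a\|_{L^{\alpha+1}(\R^4)}+\|\E a\|_{L^r_tL^\infty_x}\le C\|a\|_{L^2},\qquad
\|\E a\|_{L^q(\R^4)}\le C_q\|a\|_{L^\infty}\quad(q>3).
\end{equation}
The first bound follows from the Strichartz and Bernstein inequalities. The second is Tao's restriction theorem for the paraboloid \cite[Corollary 1.2]{T1}.

By the first bound, $1_\Omega\NN$ is a real $C^2$ map of $L^2(\Omega)$, with derivatives bounded on bounded sets. The equation
$$
i\partial_\tau a=1_\Omega\NN(a)
$$
conserves the $L^2$ norm and defines a flow $S(\tau)$. By the second bound with $q=\alpha$, the map $\NN$ is Lipschitz from bounded sets of $L^\infty(\Omega)$ to bounded continuous functions. So the flow also exists in $L^\infty(\Omega)$ for short times.

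Let $\mathcal C$ be the class of $a\in L^\infty(\Omega)$, extended by zero, such that $\|a(\cdot+h)-a\|_{L^2}\le C|h|^c$ for some $c,C>0$. It is stable under composition with locally H\"older maps of several variables which vanish at $0$. Since $\NN$ commutes with translations of $\xi$, Gronwall's lemma shows that the flow preserves $\mathcal C$, with uniform constants, as long as it is bounded in $L^\infty$. Finally we put
$$
\mathcal Da=K^{s+3/2}a(K\,\cdot).
$$

\begin{proposition}\label{orbit}
If $K$ is large, there are times $\tau_1,\dots,\tau_I\ge0$ and functions $m_1,\dots,m_I\in\mathcal C$, with $|m_i|\le1$ and $m_I$ supported in $KB$, such that $1_B$ is a fixed point of
\begin{equation}\label{period}
a\longmapsto \mathcal D\,m_IS(\tau_I)\cdots m_1S(\tau_1)a .
\end{equation}
The differential $\mathcal A$ of this map at $1_B$ is a compact real linear operator on $L^2(B)$. There is $c_0\in]0,\frac12]$ such that every point $a$ on the orbit of $1_B$ satisfies
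\begin{equation}\label{tail}
\|1_{|t|+|x|\ge R}\,\E a\|_{L^r_tL^\infty_x}\le CR^{-c_0},\qquad R\geq1 .
\end{equation}
\end{proposition}

The proof uses three lemmas. A step function means a finite linear combination of indicator functions of cubes. The first lemma creates new frequencies.

\begin{lemma}\label{spread}
If $0<|\xi_3|<\sqrt2$, there is a step function $b$, supported in the open unit ball, with $\NN(b)(\xi_3)\ne0$.
\end{lemma}

\begin{proof}
Put $\xi_0=0$ and write $\xi_3=\xi_1+\xi_2$, where $\xi_1,\xi_2$ are orthogonal and of equal length, which is less than $1$. Take $\phi\in C_0^\infty$ such that $\E\phi(0,\cdot)$ is nonnegative, and positive at $0$. Let $b_k=d^{-3}\phi((\cdot-\xi_k)/d)$ and $\theta_k=x\cdot\xi_k-t|\xi_k|^2$, so that $\theta_3=\theta_1+\theta_2$. Then
$$
\E b_k(t/d,x/d)=e^{i\theta_k/d}(\E\phi)(dt,x-2t\xi_k).
$$
As $d\to0$, the last factor tends to $\phi_k=\E\phi(0,x-2t\xi_k)$. The product of two such factors with different $k$ is dominated by a fixed integrable function, because the velocities differ. The pair $(\theta_1,\theta_2)/d$ equidistributes modulo $2\pi$.

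Let $b=b_0+\varepsilon b_1+\varepsilon b_2$. Averaging over the two phases and using Taylor's formula for $F\in C^3$, we get
$$
\lim_{d\to0}d^4\langle\NN(b),b_3\rangle
=\varepsilon^2\,\frac{\alpha^2-1}4\iint\phi_0^{\alpha-2}\phi_1\phi_2\phi_3\,dx\,dt+O(\varepsilon^3).
$$
This is not zero for small $\varepsilon$. Thus $\NN(b)$ is nonzero at a point within $O(d)$ of $\xi_3$. It remains to translate $b$ by $O(d)$ and to approximate it uniformly by a step function.
\end{proof}

The second lemma describes the possible changes of $|a|^2$. Set $\mathcal V(b)=\Im(\bar b\,\NN(b))$.

\begin{lemma}\label{span}
Let $O$ be a bounded convex open set, and let $q\in C_0^\infty(O)$ be real and orthogonal to $1$, to the coordinates of $\xi$ and to $|\xi|^2$. Then $q$ is a uniform limit of finite sums $\sum\mathcal V(b_i)$, where the $b_i$ are step functions supported in $O$.
\end{lemma}

\begin{proof}
We have $\mathcal V(\bar b)=-\mathcal V(b)$, and $\mathcal V$ is homogeneous and continuous in $L^\infty$. By the Hahn--Banach theorem, it suffices to show that a measure $\mu$ on $O$ which annihilates $\mathcal V(b)$ for all $b\in C_0^\infty(O)$ is a combination of the five functions in the statement. Since $\mathcal V$ commutes with translations, we may mollify $\mu$, shrink $O$, and assume that $\mu$ is smooth.

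Let $H(b)=\|\E b\|_{L^{\alpha+1}}^{\alpha+1}$. For a real polynomial $Q$,
$$
\frac d{d\tau}H(e^{i\tau Q}b)=(\alpha+1)\int Q\,\mathcal V(e^{i\tau Q}b)\,d\xi .
$$
In particular $\mathcal V(b)$ is orthogonal to affine functions. Now $\mathcal V$ commutes with dilations up to a positive factor. We test $\mu$ on $b((\cdot-\xi_0)/d)$ and let $d\to0$. This shows that the Hessian form $Q$ of $\mu$ at $\xi_0$ annihilates $\mathcal V(b)$ for every $b\in C_0^\infty(\R^3)$.

Hence $H(e^{i\tau Q}b)$ is independent of $\tau$. By density this remains true for $b=e^{-|\xi|^2}$. If $q_1,q_2,q_3$ are the eigenvalues of $Q$, then for this Gaussian
$$
H(e^{i\tau Q}b)=c\int_\R\prod_{k=1}^3\big(1+(t-\tau q_k)^2\big)^{-\frac{\alpha-1}4}dt .
$$
The case of equality in H\"older's inequality gives $q_1=q_2=q_3$. So the Hessian of $\mu$ is scalar at each point. It is constant, because $\partial_i\partial_j^2\mu=\partial_j(\partial_i\partial_j\mu)=0$ for $i\ne j$.
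\end{proof}

We write $a\rightsquigarrow a'$ if $a'$ is obtained from $a$ by finitely many operations of two kinds: multiplication by $m\in\mathcal C$ with $|m|\le1$, and the flow $S(\tau)$, $\tau\geq0$, within its time of existence in $L^\infty$. The third lemma says that any part $b$ of $a$ can be made to act alone.

\begin{lemma}\label{step}
Let $a\in\mathcal C$ with $|a|\le M$, and suppose that $|a|$ is bounded below on $\{a\ne0\}$. Let $b$ be a step function with $|b|\le|a|$. For $0<\tau\le\tau(M)$ there is $b'\in\mathcal C$ such that
$$
|b\pm b'|=|a|,\qquad \|\NN(b\pm b')-\NN(b)\|_{L^\infty}\le\tau .
$$
Consequently
\begin{equation}\label{onestep}
a\rightsquigarrow b+b'-i\tau1_\Omega\NN(b)+O(\tau^2),
\end{equation}
where the error is in $L^\infty$ and its constant depends only on $M$ and $\Omega$.
\end{lemma}

\begin{proof}
Let $b''=i(b/|b|)(|a|^2-|b|^2)^{1/2}$, with $b/|b|=1$ where $b=0$. Put $b'=\sum_Q\pm1_Qb''$, where $Q$ runs over a grid of cubes of side $d$. By scaling and Galilean invariance, $\|\E(1_Qb'')\|_{L^4}\le Cd^{1/4}\|1_Qb''\|_{L^2}$. The Khinchin and Minkowski inequalities give signs for which $\|\E b'\|_{L^4}\le Cd^{1/4}$. Interpolating with \eqref{ext}, we find $\|\E b'\|_{L^\alpha}\to0$ as $d\to0$, which proves the first assertion. To get \eqref{onestep}, multiply $a$ by $1_{a\neq0}(b+b')/a$ and apply $S(\tau)$.
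\end{proof}

\begin{proof}[Proof of Proposition~\ref{orbit}]
Let $O$ be the interior of the convex hull of $B'\cup KB'$. Its closure is interior to $\Omega$. Take $\phi\in C_0^\infty({\rm int}\,B')$ with $\phi\ge1_B$. The five moments in Lemma~\ref{span} of $2K^{-2s-3}\phi(\cdot/K)$ are $O(K^{2-2s})$. Since $s>1$, we can fix $K$ so large that some real $\phi'\in C_0^\infty({\rm int}\,B)$ with $|\phi'|\le\frac18$ has the same moments. Lemma~\ref{span} then applies to
$$
q=2K^{-2s-3}\phi(\cdot/K)-\phi' .
$$

We first fill $O$. Suppose that $|a|$ is bounded below on a finite union of balls $X$ and vanishes elsewhere. Suppose also that $\NN(b)(\xi_3)\ne0$ for some step function $b$ supported in $X$ and some $\xi_3\in{\rm int}\,\Omega$. Apply \eqref{onestep} to a small multiple of $b$, and then multiply by an indicator function. This adds to $X$ a ball around $\xi_3$, and changes $|a|$ on $X$ as little as we wish.

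The possibility of adding this ball depends only on $X$, and persists if $X$ is enlarged. Let $X_\infty$ be the union of the interiors of all the sets obtained in this way from $B$. Every compact subset of $X_\infty$ lies in one of them. By Lemma~\ref{spread}, translated and dilated, if $X_\infty$ contains an open ball, then it contains the part in ${\rm int}\,\Omega$ of the concentric ball with $\sqrt2$ times the radius. So with each of its points, $X_\infty$ contains the largest open ball in $\Omega$ centered there. By connectedness $X_\infty={\rm int}\,\Omega$. Therefore $1_B\rightsquigarrow a_1$, where $a_1$ vanishes outside $O$, and $|a_1|$ is bounded below on $O$ and is at least $\frac12$ on $B$.

We next move the mass. By Lemma~\ref{span} there are $\eta>0$ and $q'=\sum\mathcal V(b_i)$ such that $|a_1|^2$ and $|a_1|^2+q'$ are at least $\eta$ on $O$, and
$$
|a_1|^2+q'\ge\tfrac32K^{-2s-3}\quad\text{on }KB .
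$$
By homogeneity we may write instead $q'=L\sum\mathcal V(b_i)$, with $L>0$ and $|b_i|^2\le\eta/4$.

Let $a$ be supported in $\overline O$ with $|a|^2\ge\eta/2$ there. Apply \eqref{onestep} with $b=b_i$, multiply by $1_O(b-b')/(b+b')$, apply $S(\tau)$ again and multiply by $1_O$. The two contributions of $b'$ cancel, and $|a|^2$ changes by $4\tau\mathcal V(b_i)+O(\tau^2)$. We run $k$ times through all the indices $i$, with $4k\tau=L$. During this process $|a|^2$ stays within $O(1/k)$ of the segment from $|a_1|^2$ to $|a_1|^2+q'$. For large $k$ every step is therefore allowed, and we reach $a_2$ with $|a_2|^2\ge K^{-2s-3}$ on $KB$. The last multiplier is $K^{-s-3/2}1_{KB}/a_2$. This gives the fixed point.

If $h_n\rightharpoonup0$ in $L^2(\Omega)$, then $\E h_n$ is bounded in $L^{\alpha+1}$ and tends to zero locally uniformly. Hence $1_\Omega\NN'(a)$ is compact, and the differential of $S(\tau)$ is the identity plus a compact operator. Since $m_I$ vanishes on $B$, the operator $\mathcal A$ is compact.

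Finally, the orbit is bounded in $\mathcal C$. Mollify a point $a$ of it at scale $R^{-\varepsilon}$. The error is $O(R^{-c\varepsilon})$ in $L^2$, and we apply \eqref{ext} to it. The image under $\E$ of the mollified function is $O(R^{C\varepsilon}(1+|t|+|x|)^{-3/2})$. Taking $\varepsilon$ small gives \eqref{tail}.
\end{proof}

\section{Circuits}

From now on $K$ is fixed, $N$ is a large parameter, and
$$
\Lambda=\exp\sqrt{\log N},\qquad \gamma=\Lambda^{-20}.
$$
A smooth function depending on $N$ is \emph{tame} if it and each of its derivatives are bounded by $N^{o(1)}$. A function $f$ of $\lambda$ and of other variables is \emph{regular} if it is supported in $\Lambda^{-2}\le\lambda\le\Lambda^2$ and
\begin{equation}\label{regular}
|\partial_\lambda^l\partial^\beta f|\le N^{3l/4+o(1)}\quad\text{for all }l,\beta,
\end{equation}
where $\partial^\beta$ acts on the other variables. A function is \emph{negligible} if its Schwartz seminorms are $O(N^{-\infty})$. All bounds are uniform over the objects which occur for a given $N$.

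We use two elementary facts. First, a function with bounded support which is $O(N^{-\infty})$ in $L^2$, and has polynomially bounded derivatives, is negligible. Second, let a tame function be periodic or have bounded support. Then its Fourier transform is negligible beyond a frequency $R=N^{o(1)}$ which depends only on its bounds. Indeed this holds beyond $N^{1/k}$ for each $k$, and we let $k$ tend to infinity slowly with $N$. The same applies to regular functions, in the variables other than $\lambda$.

Let $\T=\R/2\pi\Z$, and let $\mathcal H=L^2(\T^2_\vartheta)$ with the normalized measure. We denote by $\one$ the constant function, by $\Pi_0$ the mean over $\T^2$, and by $\Pi_1$ the mean in $\vartheta_2$. A \emph{state} is a function of $(\lambda,y)$, $y\in\R^2$, with values in $\mathcal H$. A \emph{circuit} is a finite sequence of the following \emph{gates}.
\begin{itemize}
\item[(G1)] Multiplication by $e^{i\lambda W(y,\vartheta)}$, with $W$ real and tame.
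\item[(G2)] Multiplication by $e^{i\lambda\Sigma(\vartheta_1)}$, with $N^{-1/2}\Sigma$ real and tame. It may only be applied to a state on whose support $\Sigma$ is locally constant, up to a negligible error in the state.
\item[(G3)] The operators $e^{i\lambda D\Pi_i}$, $i=0,1$, with $D\ge-1$. When $D>1$ we speak of a \emph{long delay}.
\item[(G4)] The projections $\Pi_0$ and $\Pi_1$.
\end{itemize}
The point is that $W$, $\Sigma$ and $D$ are independent of $\lambda$.

\begin{proposition}\label{circuits}
There are circuits which act as follows, up to negligible errors, on every state $f(\lambda,y)\one$ with $f$ regular and supported in $|y|\le1$.

{\rm (a)} A circuit of $O(\log^4N)$ gates leaves $f$ unchanged if $f$ is supported in $\lambda\in[\lambda_-,\lambda_+]$, and its projections then remove nothing. It maps $f$ to $0$ if $f$ vanishes within distance $\gamma$ of this interval.

{\rm (b)} Let $m(\lambda,y)$ be tame with $|m|\le1-\gamma$. A circuit of $N^{o(1)}$ gates maps $f$ to $mf$ if $f$ is supported in $\lambda\in[\lambda_-,\lambda_+]$.

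{\rm (c)} Let $\delta=N^{-1/2+o(1)}$ and $n_0=\lfloor\lambda_-/\delta\rfloor$. There is a union $G\subset[\lambda_-,\lambda_+]$ of $O(1/\delta)$ intervals, whose complement in $[\lambda_-,\lambda_+]$ has measure $O(\gamma\log N)$, and a circuit of $O(\log^3N)$ unitary gates which multiplies $f$ by
$$
-\exp\big(2\pi i\lambda^2/\delta^2-4\pi in_0\lambda/\delta\big)
$$
if $f$ is supported in $\lambda\in G$. Its long delays add up to at most $16\pi\lambda_+/\delta^2$. On each interval of $G$, each of them acts either as the identity or as the scalar $e^{i\lambda D}$. Those of the second kind add up to at most $4\pi(\lambda/\delta-n_0)/\delta$.

Long delays occur only in {\rm (c)}. All intermediate states are regular once these scalar factors are removed.
\end{proposition}

We use Long's exact form \cite{Lo} of Grover's algorithm. For a unit vector $e$, let $P_e$ be the orthogonal projection on $e$.

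\begin{lemma}\label{grover}
Let $\Pi$ be an orthogonal projection, $0<\phi<\pi$, and $\mathcal G=e^{i\phi P_e}e^{i\phi\Pi}$. If $\Pi e=0$, then $\mathcal G^ke=e^{ik\phi}e$. If
$$
\|\Pi e\|\sin\frac\phi2=\sin\frac\pi{4k+2},\qquad \|\Pi e\|<1,
$$
then $\mathcal G^ke$ equals $\Pi e/\|\Pi e\|$ times a unimodular number depending only on $k$ and $\phi$.
\end{lemma}

\begin{proof}
The first case is clear. In the second, put $\theta=\pi/(4k+2)$. On the plane spanned by $\Pi e$ and $(1-\Pi)e$, the operator $e^{-i\phi}\mathcal G$ has determinant $1$ and trace $2\cos2\theta$. Its matrix in this basis depends only on $k$ and $\phi$. Let $c_l$ be the coefficient of $(1-\Pi)e$ in $(e^{-i\phi}\mathcal G)^le$. One computes $c_0=1$ and $c_1=1-4\sin^2\theta$. The Cayley--Hamilton theorem gives $c_l=\cos((2l+1)\theta)/\cos\theta$, so $c_k=0$.
\end{proof}

For $k=N^{o(1)}$, an error $O(N^{-\infty})$ in $e$ only causes such an error in the conclusion. We always take $\phi=\lambda/\lambda_+$, so that $e^{\pm i\phi\Pi_i}$ are gates. The next lemma prepares states which depend on $\lambda$ in a prescribed way.

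\begin{lemma}\label{prepare}
Let $v(\lambda,y,\vartheta_1)$ be tame, of mean zero in $\vartheta_1$, and supported in $\lambda_-/2\le\lambda\le2\lambda_+$. Suppose that $\int|\partial_\lambda v|\,d\lambda\le A$ for all $y,\vartheta_1$, with $A\ge1$. Let $k$ be an integer with $CA\log N\le k\le N^{o(1)}$. There is a circuit $\mathcal P_v$ of $O(k)$ unitary gates of types {\rm (G1)} and {\rm (G3)}, without long delays, such that, up to $O(N^{-\infty})$,
$$
\mathcal P_v\one=p_k(\lambda)v\quad\text{where }\|v\|_{\mathcal H}=1,
$$
$$
\|\Pi_1\mathcal P_v\one\|\le1-c/\log N\quad\text{where }\|v\|_{\mathcal H}=0,\ \Lambda^{-2}\le\lambda\le\Lambda^2 .
$$
Here $|p_k|=1$, and $p_k$ is independent of $v$.
\end{lemma}

\begin{proof}
Let $\tilde v=v/\sin(\phi/2)$, extended to $\lambda<0$ by $\tilde v(-\lambda)=\overline{\tilde v(\lambda)}$. The function
$$
M(t,y,\vartheta_1)=\frac i{2\pi}\int e^{-i\lambda t}\,\tilde v\,\frac{d\lambda}\lambda
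$$
is real and tame. It satisfies $|M|+|\partial_tM|\le CA\langle t\rangle^{-1}$ and $\int e^{i\lambda t}\partial_tM\,dt=\tilde v$. With a negligible error we cut it off to $|t|\le R$, for some $R=N^{o(1)}$ with $R\geq\Lambda^2$.

Define $\varpi\le\log N$ by $\sinh\varpi=2R$. Let $W_0$ be a real tame function on $\T$ with $W_0(\theta)=\sinh(\varpi\theta)$ for $|\theta|\le1$. Put $\varepsilon=\sin\frac\pi{4k+2}$ and
$$
\vartheta_2=\theta+2\pi\varepsilon\,1_{|\theta|\le1}\,M(W_0(\theta),y,\vartheta_1).
$$
Since $W_0'=\varpi\langle W_0\rangle$ on $[-1,1]$, we have $|\partial\vartheta_2/\partial\theta-1|\le\frac12$. So this is a diffeomorphism of $\T$, and $W(y,\vartheta)=W_0(\theta)$ is tame. For $e=e^{i\lambda W}\one$, changing variables gives
$$
\Pi_1e=p(\lambda)+\varepsilon\tilde v,\qquad p(\lambda)=\frac1{2\pi}\int_\T e^{i\lambda W_0}d\theta .
$$
Thus $\Pi e=\varepsilon\tilde v$ for $\Pi=\Pi_1-\Pi_0$. We take $\mathcal P_v=\mathcal G^ke^{i\lambda W}$, with $\mathcal G$ as in Lemma~\ref{grover}. It is a circuit because
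$$
e^{i\phi P_e}=e^{i\lambda W}e^{i\phi\Pi_0}e^{-i\lambda W},\qquad e^{i\phi\Pi}=e^{i\phi\Pi_1}e^{-i\phi\Pi_0}.
$$
The first assertion follows from Lemma~\ref{grover}. Where $v$ vanishes, $\mathcal G^ke=e^{ik\phi}e$ for any value of $\phi$, and so $\|\Pi_1\mathcal P_v\one\|=|p(\lambda)|$. With $t_1=\max(1,1/\lambda)\le R$ we have
$$
1-|p(\lambda)|\ge\frac1{2\pi\varpi}\inf_{\tau\in\R}\int_0^{t_1}\big(1-\cos(\lambda t-\tau)\big)\frac{dt}{\langle t\rangle}\ge\frac c\varpi .\qedhere
$$
\end{proof}

We also need functions which oscillate rapidly in $\lambda$.

\begin{lemma}\label{periodic}
Let $\Theta$ be tame and $1$-periodic, with $|\Theta|\le1$ and variation $O(1)$ over a period. Let $d\ge N^{-1/2-o(1)}$. There is a circuit $\mathcal R_\Theta$ of $O(\log^2N)$ unitary gates, without long delays, such that for $\lambda\in[\lambda_-,\lambda_+]$, up to $O(N^{-\infty})$,
$$
\mathcal R_\Theta\one=p(\lambda)\Theta(\lambda/d)\one\ \text{ if }|\Theta(\lambda/d)|=1,\qquad
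\Pi_0\mathcal R_\Theta\one=0\ \text{ if }\Theta(\lambda/d)=0 .
$$
Here $|p|=1$, and $p$ is independent of $\Theta$ and $d$.
\end{lemma}

\begin{proof}
Up to a negligible error, $\Theta(x)=\sum_{|l|\le R}c_le^{2\pi ilx}$ with $R=N^{o(1)}$. Let $q_l$, $|l|\le R$, be proportional to $\langle l\rangle^{-1}$, with sum one. Then $|c_l|\le Cq_l\log N$.

Choose disjoint arcs of $\T$ of lengths $q_l$, and one more arc of length $1$. In the middle thirds of these arcs place functions $e_l(\vartheta_1)$ and $e_*(\vartheta_1)$. They are rescaled copies of a fixed bump function of mean zero, normalized in $\mathcal H$. Take $\Sigma$ as in (G2), equal to $2\pi l/d$ near the support of $e_l$ and to $0$ near that of $e_*$. With $k=\lceil C\log N\rceil$ and $\varepsilon=\sin\frac\pi{4k+2}$, put
$$
v=\sum_lq_l^{1/2}e_l,\qquad
v'=\frac\varepsilon{\sin(\phi/2)}\sum_l\bar c_l\,q_l^{-1/2}e_l+c_*(\lambda)e_* .
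$$
For $C$ large the first term of $v'$ has norm at most $\frac12$, and we choose $c_*>0$ so that $\|v'\|=1$. Since $|e_l|\le Cq_l^{-1/2}$, Lemma~\ref{prepare} applies to $v$ and $v'$ with $A=O(1)$, after a fixed cutoff in $\lambda$.

For $e=e^{i\lambda\Sigma}v$ we have $\langle e,v'\rangle=\varepsilon\Theta(\lambda/d)/\sin(\phi/2)$. By Lemma~\ref{grover},
$$
\mathcal R_\Theta=\mathcal P_{v'}^{-1}\big(e^{i\phi P_e}e^{i\phi P_{v'}}\big)^ke^{i\lambda\Sigma}\mathcal P_v
$$
has the required properties. The two operators in the bracket are realized as the conjugates of $e^{i\phi\Pi_0}$ by $e^{i\lambda\Sigma}\mathcal P_v$ and by $\mathcal P_{v'}$. The gates $e^{\pm i\lambda\Sigma}$ only meet states in the span of the $e_l$ and $e_*$, as (G2) demands.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{circuits}]
Let $\beta(\lambda)$ be a tame cutoff of variation $2$, equal to $1$ on $[\lambda_-,\lambda_+]$ and supported within distance $\gamma$ of it. Put $v_0=\beta e^{i\vartheta_1}$. For (a), repeat $\Pi_0\mathcal P_{v_0}^{-1}\Pi_1\mathcal P_{v_0}$ about $\log^3N$ times. For (b), take $\Pi_0\mathcal P_{v_0}^{-1}\mathcal P_v$, with the same $k$ in both factors and
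$$
v=\beta\big(me^{i\vartheta_1}+(1-|m|^2)^{1/2}e^{2i\vartheta_1}\big).
$$

For (c), write $\lambda/\delta=n+x$ with $n\in\Z$ and $0\le x<1$. Write $n-n_0=\sum_{i<i_0}\epsilon_i2^i$ with $\epsilon_i\in\{0,1\}$ and $2^{i_0}\le4\lambda_+/\delta$. Modulo $2\pi$,
$$
2\pi\lambda^2/\delta^2-4\pi n_0\lambda/\delta\equiv2\pi x^2+\lambda\sum_i\epsilon_iD_i,\qquad D_i=4\pi2^i/\delta .
$$
The digit $\epsilon_i$ is a function of $\lambda$ of period $2^{i+1}\delta$, and $-e^{2\pi ix^2}$ has period $\delta$. We smooth each of these functions on a fraction $\gamma$ of its period, around its singular points, and obtain tame functions $\Theta_i$ and $\Theta$. Let $G$ be the complement of the intervals where we have smoothed.

On $G$, the circuit $\mathcal R_1^{-1}\mathcal R_\Theta$ multiplies $\one$ by $-e^{2\pi ix^2}$. The circuit $\mathcal R_{\Theta_i}^{-1}e^{i\lambda D_i\Pi_0}\mathcal R_{\Theta_i}$ multiplies it by $e^{i\lambda\epsilon_iD_i}$. In both cases the inverse circuit retraces the states of the direct one, so (G2) is respected. Their product proves (c).

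It remains to check regularity. Every gate is a contraction of $\mathcal H$. Apply a derivative of order $k$ in the vector fields $\partial_y$, $\partial_\vartheta$, $N^{-3/4}\partial_\lambda$. By the Leibniz rule, one gate increases its $\mathcal H$ norm by at most $N^{C_k}$ times the derivatives of lower order. There are $N^{o(1)}$ gates, so by induction on $k$ all derivatives are polynomially bounded. The errors above, multiplied by $f$, are therefore negligible. We may now factor out the long delays and ignore derivatives of $\Sigma$. The same argument then applies with $N^{o(1)}$ in place of $N^{C_k}$, and gives \eqref{regular}.
\end{proof}

\section{A refocusing parametrix}

The goal of this section is to construct a piece of metric which carries a pulse from one focus to the next. Fix $\sigma\in]s,s_1[$ so close to $s$ that
\begin{equation}\label{sigma}
\sigma-s\le\kappa\theta_0,\quad\text{where }\theta_0=\frac{\sigma-s_0}2,\qquad\text{and}\qquad\alpha(\sigma-s)\le\frac12 .
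\end{equation}
We use the following norms, which are preserved by $U(t)$:
$$
\|f\|_{(k)}=N^{s-k}\|(1+P)^{k/2}f\|_{L^2(dv_g)},\qquad \|f\|_N=\|f\|_{(\sigma)}+\|f\|_{(3/2)} .
$$
A \emph{remainder of size $\eta$} is a function
$$
\rho(t)=\int_{-\infty}^tU(t-t')e(t')\,dt'+\sum_i1_{t\ge t_i'}U(t-t_i')e_i
$$
with $\int\|e\|_N\,dt'+\sum\|e_i\|_N\le\eta$. Given a point $x_n$ and a time $t_n$, we put
$$
\E_na(t,x)=N^{3/2-s}(\E a)\big(N^2(t-t_n),N(x-x_n)\big),\qquad J_na=\E_na(t_n,\cdot).
$$
Suppose that $a(\lambda\omega)$ is regular. Stationary phase in $\omega$ and integration by parts in $\lambda$ show that $J_na$ is negligible for $|x-x_n|\geq1$, and that
\begin{equation}\label{away}
|\E_na|\le N^{1/2-s+o(1)}\quad\text{if }|x-x_n|\ge1\text{ or }|t-t_n|\ge1/N .
\end{equation}

A \emph{cell} is a metric on a slab $z_0\le z\le z_0+\ell$ which is Euclidean for $|Y|\ge3$ and within distance $3$ of the two faces. Its \emph{foci} are the points where the axis $Y=0$ meets the faces. Let $\Omega^\sharp$ be the set of $\lambda\omega$ such that $\omega$ is at distance at least $\gamma$ from $\pm\partial\Gamma$ and, in case $\omega\in\pm\Gamma$, the number $\lambda$ is at distance at least $\gamma$ from $[\lambda_-,\lambda_+]$.

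\begin{proposition}\label{cell}
Fix the bounds in \eqref{regular}. Let $m=1$ (a plain cell), or let $m$ be tame and supported in $\Omega$ with $|m|\le1-\gamma$ (a control cell). For large $N$ there exist:
\begin{itemize}
\item a cell which satisfies \eqref{H} with constants independent of $N$;
\item a time $T$ with $2\le NT\le N^{o(1)}$, and $NT\le C\log^6N$ for a plain cell;
\item a cutoff $0\le\chi\le1$ supported in $\Omega$, equal to $1$ on $\Omega$ outside a set of measure $\Lambda^{-19}$, with $|\partial_\lambda^l\partial_\omega^\beta\chi|\le C_{l\beta}N^{3l/4}\gamma^{-|\beta|}$ for absolute constants $C_{l\beta}$.
\end{itemize}
Let $g$ be a metric satisfying \eqref{H} which is made of cells and is Euclidean elsewhere. Suppose that it contains this cell, with foci $x_0,x_1$, and put $t_0=0$, $t_1=T$. Then the following holds for regular $a$, with $|v|\le N^{1-s+o(1)}$ and with a remainder $\rho$ of size $N^{-1/2+o(1)}$.

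{\rm (i)} If ${\rm supp}\,a\subset{\rm supp}\,\chi$, then for $0\le t\le1$
$$
U(t)J_0a=1_{t<T}\big(\E_0a+\E_1(ma)\big)+1_{t\ge T}U(t-T)J_1(ma)+v+\rho .
$$
For a plain cell, $\rho$ has size $N^{-1+o(1)}$ and $v$ vanishes for $t\ge T$.

{\rm (ii)} If both cells adjacent to $x_0$ are copies of the plain cell and ${\rm supp}\,a\subset\Omega^\sharp$, then $U(t)J_0a=v+\rho$ for $1/N\le t\le1$.
\end{proposition}

We first work at fixed frequency. A \emph{beam} is a function $\Psi(\lambda,x)$ such that, on its domain,
\begin{equation}\label{beam}
|\Psi|\le N^{1/2+o(1)},\qquad\|(\Delta_g+N^2\lambda^2)\Psi\|_{H^k}\le N^{k+o(1)},\quad k=0,2 .
\end{equation}
We also require it to be locally a sum of $N^{o(1)}$ terms
\begin{equation}\label{path}
e^{iN\lambda\psi(x)}A(\lambda,x),\qquad|\partial_\lambda^l\partial_x^\beta A|\le N^{C_\beta+3l/4+o(1)} .
\end{equation}
The function $\psi$ is called the \emph{optical path}. When long delays are present, it may depend on the interval of $G$ which contains $\lambda$.

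An \emph{element} is a metric on a slab which satisfies \eqref{H} uniformly in $N$, and is Euclidean near the faces and for $|Y|\ge3$. It \emph{transforms} $f(\lambda,Y)$ into $f'(\lambda,Y)$ if it carries a beam which, in $|Y|<3$, equals $e^{iN\lambda z}f$ near the first face and $e^{iN\lambda z}f'$ near the second. Amplitudes are regular and supported in $|Y|\le2$. A Euclidean slab of length $N^{o(1)}$ transforms $f$ into itself. A slab of unit length can also absorb a negligible change of $f$.

Several elements come from one observation. Given a function $\psi$ and a vector field $V$ with $V\psi=1$, consider the metric
\begin{equation}\label{design}
g=d\psi^2+|dx-V\,d\psi|^2 .
\end{equation}
Then $\nabla_g\psi=V$ and $|V|_g=1$. If $A$ solves $2VA+({\rm div}_gV)A=0$, we have
$$
(\Delta_g+N^2\lambda^2)(e^{iN\lambda\psi}A)=e^{iN\lambda\psi}\Delta_gA .
$$
When $d\psi$ and $V$ are bounded with all their derivatives, the transport equation preserves regularity over distances $o(\log N)$. We use four kinds of elements.

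{\bf Transport.} Take $\psi=z$ and $V=\partial_z+X(z,Y)$, where $X$ is tangent to the planes $z={\rm const}$ and supported in $|Y|\le2$. Over a length $o(\log N)$, this pushes $f$ forward by the flow of $X$, as a half density. In particular we can rotate $f$, and dilate it near the axis by factors $N^{\pm o(1)}$.

{\bf Plates.} Let $h(z)$ increase from $0$ to $1$, and take
$$
g=n^2dz^2+dY^2,\qquad n=1+h'(z)W(Y)/N,\qquad \Psi=e^{iN\lambda z+i\lambda h(z)W}f .
$$
Then $n^{-1}\partial_z\Psi=iN\lambda\Psi$, so that $(\Delta_g+N^2\lambda^2)\Psi=n^{-1}{\rm div}_Y(n\nabla_Y\Psi)$. This transforms $f$ into $e^{i\lambda W}f$ if $W$ is tame, or if $W$ is locally constant on the support of $f$. When $N^{-1/2}W$ is tame, unit length suffices, and $n\to1$ with all derivatives. When $W$ is $D\ge0$ times a fixed nonnegative cutoff, we use the length $1+D/(Nn_*)$, with $n_*=16\lambda_+/\lambda_-$. In both cases \eqref{H} holds uniformly.

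{\bf Necks.} Let $w_0=N^{-o(1)}\le1$. Choose $w(z)\le w_0$, equal to $w_0$ near the faces, such that $w'/w$ is bounded with all its derivatives and
$$
\int(w^{-2}-w_0^{-2})\,dz=N .
$$
This is possible in a length $O(\log N)$, by letting $\log w$ descend to a suitable depth and come back. Necessarily $w\ge cN^{-1/2}$. Take \eqref{design} with $\psi=z$ and $V=\partial_z+X$, where $X=(w'/w)Y$ for $|Y|\le1$. In this region, with $Y=wy$, the metric is $dz^2+w^2dy^2$. Put
$$
\Psi=w^{-1}e^{iN\lambda z}A,\qquad A=e^{i\varsigma(z)\Delta_y/2\lambda}f,\qquad N\varsigma'=w^{-2}-w_0^{-2},
$$
where $\varsigma$ goes from $0$ to $1$. The derivatives of $\varsigma$ are bounded, and
$$
(\Delta_g+N^2\lambda^2)\Psi=w^{-1}e^{iN\lambda z}\Big(\partial_z^2A-\frac{w''}wA+w_0^{-2}\Delta_yA\Big).
$$
If $A$ is negligible for $|y|\ge1/(2w_0)$, we cut it off to $|y|\le 1/w_0$ and obtain a beam. In the variable $y=Y/w_0$, the neck transforms $f$ into $e^{i\Delta_y/2\lambda}f$.

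{\bf Skimmers.} Write $\varrho=|Y|$. Let $\beta(\varrho)$ be a cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty[$. Let $h(z)$ increase from $0$ to $1$ on $[z_*,z_*+1]$. Fix a smooth function $X_0$ which is zero on $[0,\frac12]$ and positive on $]1,3]$, with $X_0(1)=0<X_0'(1)$. For $z\ge z_*$ set
$$
\psi=|x|-h\beta\,(|x|-z),\qquad
V_0=\partial_z+\Big((1-h\beta)\frac\varrho z+h\beta X_0(\varrho)\Big)\partial_\varrho,\qquad V=\frac{V_0}{V_0\psi}.
$$
On $\varrho\le3$ we have $V_0\psi=1+O(1/z_*)$, and we fix the absolute constant $z_*$ large. Where $h\beta=0$ we have $\psi=|x|$ and $V=x/|x|$, so that \eqref{design} is Euclidean. We keep these last values for $z\le z_*$.

The integral curves of $V$ start as straight rays from the origin. \emph{We define $\Gamma$ as the set of directions of those which reach $z=z_*+1$ with $\varrho\le1$.} These curves remain in $\varrho\le1$. Consider a curve which reaches $z=z_*+1$ with $\varrho\ge1+c\gamma$. It satisfies $d\varrho/dz\ge c(\varrho-1)$ while $\varrho\le2$, and $d\varrho/dz\ge\min(c,2/z)$ afterwards. So it leaves the cylinder $\varrho<3$ before $Z=C\log(1/\gamma)=o(\log N)$. It then continues on a straight ray from the origin and never returns.

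On $[Z,Z+1]$ we switch off $X_0$, which makes the metric Euclidean for $\varrho\le2$. On $[Z+1,Z+2]$ we pass to the Euclidean metric by a convex combination. This only affects $2<\varrho<3$, which none of these curves visits any more. We call the resulting metric a \emph{port}.

Let $a$ be regular and vanish for $\omega$ within distance $\gamma$ of $\partial\Gamma$. The port continues the spherical wave $|x|^{-1}e^{iN\lambda|x|}a(\lambda x/|x|)$ as a beam on $|x|\ge1$. The part with directions in $\Gamma$ comes out as $e^{iN\lambda z}\mathcal Ba(\lambda,Y)$, supported in $|Y|\le1$. The operator $\mathcal B$ is a tame change of variables followed by multiplication by a positive tame function, and it commutes with rotations about the axis.

The other part is a \emph{lost wave}. Once it has left the port, it stays in $|Y|\ge3$ and meets no other element. Far away its amplitude is homogeneous of degree $-1$, so its error in \eqref{beam} decays like $|x|^{-3}$. Hence it is a beam all the way to infinity.

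We can also take $h=1$ from the start, and switch the metric on in the same way as we switched it off. The origin is then just a point of the axis. The resulting element, a \emph{skimmer}, leaves unchanged an amplitude supported in $|Y|\le\frac12$. It turns an amplitude supported in $\frac32\le|Y|\le2$ into a lost wave.

\begin{lemma}\label{gates}
Consider the circuits of Proposition~\ref{circuits}, with inputs obeying fixed bounds. There is $R=N^{o(1)}$ with the following property. Represent a state $\Phi$ by the amplitude
$$
R^{10}\,\Phi(\lambda,y,R^3y_1,R^6y_2),\qquad y=R^{10}Y .
$$
Then each gate is performed by a chain of elements, independent of the input, of length $O(\log N)$. A long delay needs an additional length $D/(Nn_*)$. Only the projections produce lost waves, and they produce none when they remove nothing.
\end{lemma}

\begin{proof}
Choose $R\ge\Lambda^{10}$ so that all states have frequencies at most $R$ in $(y,\vartheta)$, up to negligible errors. We disregard such errors below. The gates (G1) and (G2) are plates, with $W$ cut off outside $|Y|\le2$.

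Two plates and a neck with $w_0=R^{-10}$ perform
$$
\mathcal F=e^{-i\lambda|y|^2/2}e^{i\Delta_y/2\lambda}e^{-i\lambda|y|^2/2},\qquad
\mathcal Ff(y)=\frac\lambda{2\pi i}\int e^{-i\lambda y\cdot y'}f(y')\,dy' ,
$$
and $\mathcal F^4$ is the identity. The three factors act on the position $y$ and the frequency $\eta$ by shears of $(y,\eta/\lambda)$. During four applications of $\mathcal F$, both $y$ and $\eta/\lambda$ therefore remain $O(R^8)$. So the condition required for the necks holds.

The components $\Pi_0\Phi$, $(\Pi_1-\Pi_0)\Phi$ and $(1-\Pi_1)\Phi$ are represented by functions of $y$ with frequencies of modulus in $[0,R]$, $[R^3/2,2R^4]$ and $[R^6/2,2R^7]$. Put $R_0=R^2$ and $R_1=R^5$. After $\mathcal F$, the component $\Pi_i\Phi$ lies in $|y|\le R_i/10$, and $(1-\Pi_i)\Phi$ lies in $|y|\ge10R_i$.

We now transport by an outward radial field, equal to $Y$ for $|Y|\le\frac32$ and zero for $|Y|\ge2$, during the time $\log(R^{10}/R_i)$. This puts the two components in $|Y|\le\frac1{10}$ and in $\frac32\le|Y|\le2$. For $\Pi_i$ we insert a skimmer. For $e^{i\lambda D\Pi_i}$ we insert a plate with $W=D$ on $|Y|\le\frac12$ and $W=0$ on $|Y|\ge1$. Then we undo the transport and apply $\mathcal F^3$.
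\end{proof}

\begin{proof}[Proof of Proposition~\ref{cell}]
Let $x_0=0$. The \emph{entrance} of the cell consists of a port, a contraction by $R^{-10}$, and the circuit (a). In a control cell it is followed by the circuit (b), for the function $m$ written in the variables of $\mathcal B$. Then come the circuit (c), a rotation by $\pi$ about the axis, a Euclidean slab, and the mirror image of the entrance under $z\mapsto\ell-z$.

Apart from the Euclidean slab and the additional lengths of the long delays, the total length is at most some $\ell_0=N^{o(1)}$ which does not depend on $\delta$. For a plain cell we can take $\ell_0=\log^6N$. We define
$$
T=\frac{2\ell_0}{\lambda_-N},\qquad\delta^2=\frac{2\pi}{N^2T},\qquad\ell=\frac{4\pi n_0}{N\delta}=2NT(\lambda_-+o(1)).
$$
The additional lengths sum to at most $8\lambda_+NT/n_*=\ell_0$. Since $2\ell_0<\ell$, we can adjust the Euclidean slab so that the cell has length $\ell$. We take for $\chi$ a product of two cutoffs: one to $G$ at scale $N^{-3/4}$, and one at scale $\gamma$ to the points of $\Gamma$ at distance at least $\gamma$ from $\partial\Gamma$.

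Let $a$ be as in (i), and let $\Psi_0[a]=\int_{S^2}e^{iN\lambda x\cdot\omega}a(\lambda\omega)\,d\omega$. For $1\le|x|\le2$ and $\hat x=x/|x|$, stationary phase gives
\begin{equation}\label{stat}
\Psi_0[a]=\frac{2\pi}{iN\lambda|x|}\Big(e^{iN\lambda|x|}\big(a(\lambda\hat x)+r_+\big)-e^{-iN\lambda|x|}\big(a(-\lambda\hat x)+r_-\big)\Big),
\end{equation}
with $Nr_\pm$ regular. We continue the leading outgoing term through the cell. It is $N^{-1}$ times a beam. Put $a'=e^{iN^2T\lambda^2}ma$, and let $a''$ be $a'$ rotated by $\pi$ about the axis. By Proposition~\ref{circuits} and our choice of $\delta$ and $\ell$, in the Euclidean slab the continuation equals
$$
-\frac{2\pi}{iN\lambda}e^{iN\lambda(z-\ell)}\mathcal Ba'',
$$
contracted by $R^{-10}$.

This is also what we obtain from the wave in the entrance with datum $\overline{a''}$, by complex conjugation and the reflection $z\mapsto\ell-z$. That wave has no lost part, so we can use its image to continue through the mirrored entrance. The same symmetry turns $\Psi_0[\overline{a''}]$ into $\Psi_0[a'](x-x_1)$. Our continuation therefore ends as the leading incoming term of $\Psi_0[a'](x-x_1)$.

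Denote by $\Psi$ the whole continuation, with its lost waves. A plain cell has none. The optical paths are at least $1$ outside the unit balls around the foci, and they grow linearly at infinity. Except in the lost waves, they are at most
\begin{equation}\label{upper}
\ell+\frac{4\pi(\lambda/\delta-n_0)}{N\delta}-1=2NT\lambda-1 .
\end{equation}

Let $\beta_i$ be a cutoff equal to $1$ on $|x-x_i|\le1$ and supported in $|x-x_i|\le2$. Set
$$
v_1=(2\pi)^{-3/2}N^{3/2-s}(1-\beta_0-\beta_1)\int e^{-itN^2\lambda^2}\Psi\,\lambda^2d\lambda,
$$
$$
u_1=\beta_0\E_0a+\beta_1\E_1(ma)+v_1 .
$$
By \eqref{beam}, $|v_1|\le N^{1-s+o(1)}$. By \eqref{path}, integration by parts in $\lambda$ makes a term negligible where $|\psi-2Nt\lambda|\ge1$. Hence $u_1(0)=J_0a$ and $u_1(T)=J_1(ma)+v_1(T)$, up to negligible errors. For a plain cell, $v_1(T)$ is negligible by \eqref{upper}.

We compute $(i\partial_t+\Delta_g)u_1$ on $[0,T]$. The incoming part of \eqref{stat} at $x_0$ gives a negligible term for $t\ge0$. The outgoing part at $x_1$ gives a negligible term for $t\le T$. What is left comes from \eqref{beam} and from the commutators $[\Delta,\beta_i]$ applied to the terms $r_\pm$. It has the form
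$$
e(t)=N^{3/2-s}\int e^{-itN^2\lambda^2}e_\lambda\,d\lambda,\qquad\|e_\lambda\|_{H^k}\le N^{k-1+o(1)},\quad0\le k\le2 .
$$
Plancherel's theorem in $t$ gives
\begin{equation}\label{planch}
\Big(\int_\R\|e(t)\|_N^2\,dt\Big)^{1/2}\le N^{-1/2+o(1)} .
\end{equation}
Thus $\int_0^T\|e\|_N\,dt\le N^{-1+o(1)}$. Duhamel's formula proves (i) for a plain cell, since \eqref{away} allows us to remove the cutoffs $\beta_i$.

For a control cell we also follow $v_1$ on $[T,1]$. There the commutator terms are negligible by \eqref{upper}, so $v_1$ solves the equation with an error satisfying \eqref{planch}. This completes (i).

In case (ii) there is an entrance on each side of $x_0$. Directions outside $\pm\Gamma$ are lost at the ports, or miss them. The others enter the circuit (a), which turns them entirely into lost waves. We define $\Psi$ and $u_1=\beta_0\E_0a+v_1$ as before, without $\beta_1$. We conclude by \eqref{planch} on $[0,1]$ and by \eqref{away}.
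\end{proof}

\section{Nonlinear estimates and blow-up}

In this section we prove Theorems~\ref{thm1} and~\ref{thm2}. Remainders are estimated by the Strichartz inequality with loss, in the following form.

\begin{lemma}\label{strich}
Under \eqref{H}, for every bounded interval $\mathcal I$,
$$
\|U(t)f\|_{L^r(\mathcal I;L^\infty)}\le C\big((N^\kappa|\mathcal I|)^{1/r}+(N^\kappa|\mathcal I|)^{\theta_0}\big)\|f\|_N .
$$
\end{lemma}

\begin{proof}
Let $f_M$ be the part of $f$ with $\sqrt{1+P}\sim M$. By \cite[Proposition 5.2]{BT}, following \cite{BGT1}, we have $\|U(t)f_M\|_{L^rL^q}\le C\|f_M\|_{L^2}$ on intervals of length $1/M$, where $\frac2r+\frac3q=\frac32$. With the Bernstein inequalities of \cite[Section 2]{BT}, this gives
$$
\|U(t)f_M\|_{L^r(\mathcal I;L^\infty)}\le C\Big(M^{s_0}\min\big(1,(M^2|\mathcal I|)^{1/r}\big)+M^{s_1}|\mathcal I|^{1/r}\Big)\|f_M\|_{L^2}.
$$
Since $0<\theta_0<1/r$, the first terms sum over dyadic $M$ to at most $C|\mathcal I|^{\theta_0}\|f\|_{H^\sigma}$, and we use \eqref{sigma}. Since $\sigma<s_1<\frac32$, the second terms sum to at most $C|\mathcal I|^{1/r}N^{s_1-s}\|f\|_N$.
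\end{proof}

We also use the composition estimate (see \cite[Chapter 5]{RS})
\begin{equation}\label{moser}
\|F(u)\|_{H^k}\le C\|u\|_{L^\infty}^r\|u\|_{H^k},\qquad0\le k\le2 .
\end{equation}

{\bf The metric.} For each large integer $j$ we build a \emph{stage}, with
$$
N=N_j=K^j,\qquad\nu=N^{\kappa-1},\qquad\epsilon=\epsilon_j=\Lambda^{-c_0/2}.
$$
Note that $\epsilon_j=e^{-c\sqrt j}$. The number $\nu$ is the strength of the nonlinearity at one focus. Indeed, scaling gives
\begin{equation}\label{scale}
\|\E_na\|_{L^rL^\infty}=\nu^{1/r}\|\E a\|_{L^rL^\infty},\qquad
\int_\R e^{i(t_n-t)\Delta}F(\E_na)\,dt=\nu J_n\NN(a).
\end{equation}

Since $m_i\in\mathcal C$, mollification and truncation give tame functions $m_i^N$ supported in $\Omega$, with $|m_i^N|\le1-\gamma$ and $\|m_i^N-m_i\|_{L^2}\le\Lambda^{-10}$. We keep $m_I^N$ supported in $KB$. The stage consists, for $i=1,\dots,I$ in turn, of a \emph{run} of $\lceil\tau_i/\nu\rceil$ copies of the plain cell, followed by the control cell for $m_i^N$. The bounds in \eqref{regular} for which the cells are built are specified in Step 3 below. They do not depend on the metric.

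We place the stages one after the other along the positive $z$ axis. This defines $g$, and \eqref{H} holds.

The solution starts at time $0$ at the first focus of a stage $j_0$, where $j_0$ is as large as we need. Each cell is allotted its time $T$. Stage $j$ then occupies a time interval $\mathcal I_j$ with
\begin{equation}\label{duration}
|\mathcal I_j|\le CN^{-\kappa}\log^6N .
\end{equation}
So $T_\infty=\sum_{j\ge j_0}|\mathcal I_j|$ is finite, and it tends to $0$ as $j_0\to\infty$.

Within a stage we denote the foci by $x_0,\dots,x_{n_*}$ and the corresponding times by $t_0,\dots,t_{n_*}$. The cell which starts at $x_n$ has multiplier $\mathbf m_n$ and cutoff $\chi_n$, and $\chi$ is the cutoff of the plain cell. If $x_n$ lies $k$ cells after the start of the $i$-th run, we put
$$
a_n^*=S(\min(k\nu,\tau_i))\,m_{i-1}S(\tau_{i-1})\cdots m_1S(\tau_1)1_B .
$$

In each run, consider the foci which are at least $2\Lambda$ cells from both ends. We group as many of them as possible into \emph{blocks} of $\lceil\Lambda\rceil$ consecutive foci, and call these foci \emph{active}. Only $O(\Lambda)$ foci of the stage are not active. Let $\zeta$ be a cutoff equal to $1$ on the unit ball and supported in its double. Set
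$$
\zeta_n=1_{|t-t_n|\le\Lambda/N^2}\,\zeta\big(N(x-x_n)/\Lambda\big),\qquad
u_*=\sum_{n\ {\rm active}}\zeta_n\E_na_n^* .
$$
Then $\|u_*\|_{L^r(\mathcal I_j;L^\infty)}\le C$, and $\|u_*(t)\|_{(k)}\le C$ for $0\le k\le2$.

{\bf A problem with impulses.} The orbit of Section 2 may be unstable. We therefore first allow corrections, and remove them afterwards. At the beginning of stage $j$ we add $J_0h_j$ to the solution, where $h_j$ lies in a fixed finite dimensional subspace $E'$ of $C_0^\infty({\rm int}\,B)$. Between these times $u$ solves the equation in \eqref{NLS}. We start from $u(0)=J_0(a^{j_0}+h_{j_0})$, where $a^{j_0}$ is tame, bounded by $1$, supported in $B$, and within $\Lambda^{-10}$ of $1_B$ in $L^2$.

We attach profiles to $u$ as follows. On $\mathcal I_j$ let $w=u-u_*$ and write
$$
F(u)=F(w)+\sum_{n\ {\rm active}}G_n,
$$
where $G_n$ is supported in the support of $\zeta_n$. Define $g_n$ by
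\begin{equation}\label{kick}
J_ng_n=-i\,\zeta\big(D_x/(\Lambda N)\big)\int e^{i(t_n-t)\Delta}G_n(t)\,dt .
\end{equation}
Given the profile $a^j$ entering the stage, put $a_0=a^j+h_j$ and $a_{n+1}=\mathbf m_nb_n$, where
$$
b_n=\begin{cases}a_n+\chi g_n&\text{if $x_n$ is active,}\\
\chi_na_n&\text{if $n=0$ or $x_n$ is a focus of a control cell,}\\
a_n&\text{otherwise.}\end{cases}
$$
Thus ${\rm supp}\,b_n\subset{\rm supp}\,\chi_n$. Finally let $a^{j+1}=\mathcal Da_{n_*}$, which is supported in $B$. The function $J_{n_*}a_{n_*}$ of stage $j$ is the function $J_0a^{j+1}$ of stage $j+1$.

\begin{proposition}\label{stage}
Let $C_1>0$, and let $j_0$ be large. Suppose that $u$ exists up to the beginning of stage $j$, and that
$$
\|a^i-1_B\|_{L^2}+\|h_i\|_{L^2}\le C_1\epsilon_i,\qquad j_0\le i\le j .
$$
Then $u$ exists on $\mathcal I_j$ and satisfies $\|u(t)\|_{(2)}\le C$ there. Moreover
\begin{equation}\label{conclusion}
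\|u-u_*\|_{L^r(\mathcal I_j;L^\infty)}\le\epsilon_j^{9/10},\qquad
\big\|a^{j+1}-1_B-\mathcal A(a^j+h_j-1_B)\big\|_{L^2}\le\epsilon_j^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $j$ and a continuity argument. Let $y(t)=\|u(t)\|_{(\sigma)}+\|u(t)\|_{(2)}$, and let $M$ be a large constant, chosen before $j_0$. Assume that, in each stage and up to a time $t^*\in\mathcal I_j$,
\begin{equation}\label{boot}
\|w\|_{L^rL^\infty}\le\epsilon^{9/10},\qquad y\le M .
\end{equation}
We shall improve both bounds. All sources are set to zero after $t^*$, and all time norms stop at $t^*$.

Put
$$
\mu_n=\nu+\int_{|t-t_n|\le\Lambda/N^2}\|w\|_{L^\infty}^r\,dt,
$$
so that $\sum\mu_n\le C$ in each stage. We have $|G_n|\le C|u_*|(|u_*|^r+|w|^r)$. Together with \eqref{moser}, this gives
\begin{equation}\label{Gn}
\int\|G_n\|_{(0)}dt\le C\mu_n,\qquad\int\|G_n\|_{(2)}dt\le CM\mu_n,\qquad\int\|F(w)\|_N\,dt\le CM\epsilon^{9/5}.
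\end{equation}

{\bf Step 1. Sobolev norms.} By Duhamel's formula, \eqref{Gn} and interpolation, $\|u\|_{(\sigma)}$ increases by at most $CM^{3/4}$ during a stage.

For the $H^2$ norm we use the modified energy of Planchon, Tzvetkov and Visciglia \cite{PTV}. Since $F\in C^3$, the solution stays in $H^3$, which justifies the computation. Let $\varrho=|u|^2$ and $V(\varrho)=\varrho^{r/2}$. With gradients and integrals taken for $g$, the equation gives
$$
\frac d{dt}\|u_t\|_{L^2}^2=\int V'\varrho_t\,\big(-\Delta_g\varrho+2|\nabla u|^2+2V\varrho\big).
$$
Define
$$
\mathsf E=\|u_t\|_{L^2}^2-\frac12\int V'|\nabla\varrho|^2-\frac r{r+1}\|F(u)\|_{L^2}^2 .
$$
An integration by parts yields
$$
|\mathsf E'|=\Big|\int\tfrac12V''\varrho_t|\nabla\varrho|^2+2V'\varrho_t|\nabla u|^2\Big|
\le C\|u\|_{L^\infty}^{r-1}\|u_t\|_{L^2}\|\nabla u\|_{L^4}^2 .
$$

By the Sobolev inequalities, \eqref{boot} and \eqref{sigma},
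$$
\int|u|^r|\nabla u|^2\le C\|u\|_{H^{s_1}}^r\|u\|_{H^{3/2}}^2\le C_M\,\nu N^{4-2s},\qquad
\|F(u)\|_{L^2}\le C_M(\nu N^{2-s}+N^{1/2}).
$$
For the second bound we used $H^k\subset L^{2\alpha}$ with $k=\max(\sigma,\frac32-\frac3{2\alpha})$. Hence $N^{2s-4}\mathsf E=\|u\|_{(2)}^2+o(1)$.

We apply the inequality $\|\nabla f\|_{L^4}^2\le C\|f\|_{L^\infty}\|f\|_{H^2}$ separately to $u_*$ and to $w$. This gives
$$
N^{2s-4}\int|\mathsf E'|\,dt\le CM\int\|u\|_{L^\infty}^{r-1}\big(\|u_*\|_{L^\infty}+M\|w\|_{L^\infty}\big)dt\le CM .
$$
Altogether $y$ increases by at most $CM^{3/4}$ during a stage. On passing to the next stage, $y$ is multiplied by at most $K^{s-\sigma}<1$, and the impulse adds $o(1)$. Since $y(0)\le C$, we get $y\le CM^{3/4}\le M/2$ for large $M$. From now on $M$ is fixed.

{\bf Step 2. The wave emitted at a focus.} We first note that a wave of norm $N^{o(1)}\mu_n$ may be switched on at any time within $N^{-1+o(1)}$ of $t_n$. By Lemma~\ref{strich}, this changes it by $O(N^{-c}\mu_n)$ in $L^rL^\infty$. In the same way, we may replace the Duhamel integral of $G_n$ by the wave it has become at the end of its time window. All such changes below take place inside the current stage.

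By \eqref{Gn}, the frequencies of $G_n$ removed in \eqref{kick} give a remainder of size $C\Lambda^{-1/2}\mu_n$. Under the flat flow, the other frequencies stay within $O(\Lambda^2/N)+N^{-1/2}$ of $x_n$ during the window, up to a negligible error. The metric is flat there. So the wave emitted by $G_n$ can be replaced by $U(t-t_n)J_ng_n$. The support of $G_n$ and \eqref{Gn} give
\begin{equation}\label{gn}
\|g_n\|_{L^2}\le C\mu_n,\qquad|\partial^\beta g_n|\le C_\beta\Lambda^{3/2+2|\beta|}\mu_n .
\end{equation}

Let $\check\chi(\xi)=\chi(-\xi)$. Let $\chi^\sharp$ be a cutoff at scale $\gamma$ to $\Omega^\sharp\cap\{|\xi|\ge1/\Lambda\}$. We split $g_n$ into $\chi g_n$, $\chi^\sharp g_n$, $\check\chi g_n$ and a fourth part. The first part is the one included in $b_n$.

The fourth part is supported in the union of $\{|\xi|\le2/\Lambda\}$ and a subset of $\{|\xi|\le2\Lambda\}$ of measure $O(\Lambda^{-17})$. By \eqref{gn} it gives a remainder of size $C\Lambda^{-1}\mu_n$.

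We switch on the second part at time $t_n+1/N$. By Proposition~\ref{cell}(ii), it gives a function bounded by $N^{1-s+o(1)}\mu_n$ and a remainder of size $N^{-1/2+o(1)}\mu_n$.

The third part travels backwards. Its complex conjugate is $J_nb$ with ${\rm supp}\,b\subset{\rm supp}\,\chi$. By Proposition~\ref{cell}(i), $U(-T)J_nb$ and $J_{n-1}b$ differ by at most $N^{-1+o(1)}\mu_n$ in the norm $\|\cdot\|_N$. We take complex conjugates and iterate. If $n'$ is the last index of a block, then
$$
\sum_{n\in{\rm block}}U(t_{n'}-t_n)J_n(\check\chi g_n)=\sum_{n\in{\rm block}}J_{2n-n'}(\check\chi g_n)+O\Big(N^{-1+o(1)}\sum_{n\in{\rm block}}\mu_n\Big).
$$
The terms on the right are concentrated at different foci, so they are orthogonal up to negligible errors. Their sum has norm at most
$$
C\Big(\sum_{n\in{\rm block}}\mu_n^2\Big)^{1/2}\le C\Lambda^{1/2}\nu+C\sum_{n\in{\rm block}}(\mu_n-\nu).
$$
We switch it on at $t_{n'}$. There are $O(1/(\nu\Lambda))$ blocks. The backward waves of a stage therefore form a remainder of size $C\Lambda^{-1/2}+C\epsilon^{9/5}$.

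{\bf Step 3. The main pulse.} The multiplier $m_I^N$ removes the contribution of $a_0$ to $a_{n_*}$. So each $a_n$ or $b_n$ is a sum of the $g_k$ and the impulse of the current stage, and of the dilated $g_k$ of the preceding stage (or of $a^{j_0}$). Each term is multiplied by a bounded number of cutoffs and multipliers. By \eqref{gn},
\begin{equation}\label{an}
\|a_n\|_{L^2}\le C,\qquad\|a_n\|_{L^\infty}\le\Lambda^2 .
\end{equation}
For the same reason $b_n$ and the first three parts of $g_n/\mu_n$ are regular. Up to a common constant factor, which is harmless by linearity, their bounds depend only on $\zeta$, $E'$, $a^{j_0}$, the $m_i^N$ and the absolute bounds for the cutoffs. These are the bounds for which we build the cells.

We apply Proposition~\ref{cell}(i) to each $b_n$ in turn. The plain cells of a stage give remainders of total size $\nu^{-1}N^{-1+o(1)}=N^{-\kappa+o(1)}$, and their functions $v$ have disjoint time supports. There are only $I$ control cells. By \eqref{an}, the parts $(1-\chi_n)a_n$ which we cut off give remainders of size $C\Lambda^{-7}$.

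Altogether, stage $i$ creates functions whose sum is bounded by $N_i^{1-s+o(1)}$, and a remainder of size $C\epsilon_i^{9/5}$ for the norm $\|\cdot\|_{N_i}$. Since $s>1$, the bounded functions of all stages contribute at most $|\mathcal I_j|^{1/r}$ to the norm in $L^r(\mathcal I_j;L^\infty)$. By Lemma~\ref{strich} and \eqref{duration}, the remainders contribute at most
$$
Cj^3\sum_{i\le j}K^{-\kappa\theta_0(j-i)}\epsilon_i^{9/5}\le Cj^3\epsilon_j^{9/5}.
$$

What is left of $u$ on $[t_n,t_{n+1}[$ is $\E_nb_n+\E_{n+1}a_{n+1}$. We make three simplifications, at a total cost $O(N^{-c})$. By \eqref{away} we keep each term only within time $1/N$ of its focusing time. By \eqref{scale} and \eqref{an} we drop the foci which are not active. By \eqref{scale} and \eqref{gn} we replace $b_n$ by $a_n$.

Now subtract $u_*$ and use \eqref{tail}. With $\delta_n=a_n-a_n^*$, we obtain on $\mathcal I_j$
\begin{equation}\label{repr}
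w=\sum_{n\ {\rm active}}1_{|t-t_n|\le1/N}\,\E_n\delta_n+w',\qquad\|w'\|_{L^rL^\infty}\le\epsilon^{8/5}.
\end{equation}

{\bf Step 4. Comparison with the resonant equation.} On the time window of an active focus,
$$
G_n=F(u_*)+F'(u_*)w+O\big(|u_*|^{r-1}|w|^2+|u_*||w|^r\big),
$$
where $F'$ is the real differential. In the error we put one factor $u_*$ in $L^\infty L^2$ and all the others in $L^rL^\infty$. Its total norm in $L^1L^2$ over the stage is then at most $CN^{-s}\epsilon^{9/5}$. In the same way $F'(u_*)w'$ has norm at most $CN^{-s}\epsilon^{8/5}$.

In the terms $F(u_*)+F'(u_*)\E_n\delta_n$ we remove the cutoff $\zeta_n$. By \eqref{tail} and \eqref{an}, this costs $CN^{-s}\nu\epsilon^2$ at each focus. From \eqref{scale}, \eqref{kick} and \eqref{gn} we conclude that
$$
\chi g_n=-i\nu1_\Omega\big(\NN(a_n^*)+\NN'(a_n^*)\delta_n\big)+e_n,\qquad\sum\|e_n\|_{L^2}\le C\epsilon^{8/5},
$$
where the sum is over the windows which end before $t^*$. At these foci
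$$
\delta_{n+1}=\delta_n-i\nu1_\Omega\NN'(a_n^*)\delta_n+e_n+O(\nu^2).
$$

This is the Euler scheme, with step $\nu$, for the linearized resonant equation. The foci which are not active cause a further total error $O(\Lambda\nu+\Lambda^{-7})$. By \eqref{an}, a control cell multiplies $\delta_n$ by $m_i$, up to $O(\Lambda^{-7})$. The operator $1_\Omega\NN'$ is Lipschitz along each piece of the orbit. The discrete Gronwall lemma therefore gives $\|\delta_n\|_{L^2}\le C\epsilon$ for all $n$ which contribute to \eqref{repr} before $t^*$.

By \eqref{repr} and \eqref{scale}, $\|w\|_{L^rL^\infty}\le C\epsilon$. This improves \eqref{boot}. Hence $u$ exists, and \eqref{boot} holds, on all of $\mathcal I_j$. The Euler scheme then shows that $a^{j+1}-1_B=\mathcal A\delta_0+O(\epsilon^{8/5})$, which completes the proof of \eqref{conclusion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We remove the impulses by the Lyapunov--Perron method. Let $\pi$ be the spectral projection of $\mathcal A$ for the eigenvalues of modulus at least $1$. Its range $E$ is finite dimensional, and $\|(\mathcal A|_E)^{-k}\|\le Ck^{\dim E}$ for $k\geq1$. On the kernel of $\pi$, the operator $\mathcal A$ is a strict contraction for an equivalent norm. By density, we choose $E'\subset C_0^\infty({\rm int}\,B)$ so that $\pi:E'\to E$ is bijective.

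Let $\mathcal K$ be the set of sequences $(c_j)_{j\ge j_0}$ in $E$ with $\|c_j\|\le\epsilon_j$. It is convex, and compact in the product topology. Given $c\in\mathcal K$, we define the impulses successively by
$$
\pi(a^j+h_j-1_B)=c_j .
$$
As long as Proposition~\ref{stage} applies, we have
$$
\pi(a^{j+1}-1_B)=\mathcal Ac_j+e_j(c),\qquad\|e_j(c)\|\le C\epsilon_j^{3/2}.
$$
Since $\epsilon_{j+1}/\epsilon_j\to1$, it follows that $\|h_{j+1}\|\le C\epsilon_{j+1}$. The contraction on the kernel of $\pi$ then gives $\|a^{j+1}-1_B\|\le C\epsilon_{j+1}$. These constants depend only on $\mathcal A$ and $E'$. For a suitable $C_1$, Proposition~\ref{stage} therefore applies to all stages.

Each $e_k$ is a continuous function of $c_{j_0},\dots,c_k$, by the local theory in $H^2$. Define
$$
c'_j=-\sum_{k\ge j}(\mathcal A|_E)^{j-k-1}e_k(c).
$$
Then $\|c_j'\|\le C\epsilon_j\sum_{k\ge j}k^{\dim E}\epsilon_k^{1/2}\le\epsilon_j$ if $j_0$ is large. So $c\mapsto c'$ is a continuous map of $\mathcal K$ into itself. It has a fixed point, by the Schauder--Tychonoff theorem. At this point $c_{j+1}=\mathcal Ac_j+e_j$, which means that $h_j=0$ for all $j>j_0$.

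We have obtained a solution of \eqref{NLS} on $[0,T_\infty[$. Its initial datum $J_0(a^{j_0}+h_{j_0})$ is a Schwartz function with $H^1$ norm $O(N_{j_0}^{1-s})$. Both this norm and $T_\infty$ are less than $\varepsilon$ for large $j_0$.

Let $\mathcal I_j'$ be the union of the intervals $|t-t_n|\le N^{-2}$ over the active foci of stage $j$. The profiles $a_n^*$ lie in a compact subset of $L^2(\Omega)\setminus\{0\}$. By scaling and \eqref{conclusion},
\begin{equation}\label{lower}
\|u\|_{L^r(\mathcal I_j';L^\infty)}\ge c>0\quad\text{for large }j .
\end{equation}
Hence $\int_0^{T_\infty}\|u\|_{L^\infty}^r\,dt=\infty$, and $T^*=T_\infty$.

Finally, suppose that $u$ were bounded in $H^{s'}$, where we may assume $s<s'<\frac32$. Interpolation with $\|u\|_{H^2}\le CN^{2-s}$ would give $\|u\|_{L^\infty}=o(N^{3/2-s})$ on $\mathcal I_j$. Since $|\mathcal I_j'|\le CN^{-2}/\nu=CN^{-r(3/2-s)}$, this contradicts \eqref{lower}.
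\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Write the new nonlinearity as $F+F_1$, where $F$ is the pure power. Then $F_1(0)=0$ and $|\partial^kF_1(z)|\le C\langle z\rangle^{\alpha-2-k}$ for $k\le3$. The composition estimate for $C^3$ functions, applied to $F_1(Az)/A$ with $A=1+\|u\|_{L^\infty}$, gives
$$
\|F_1(u)\|_{H^k}\le C(1+\|u\|_{L^\infty})^{r'}\|u\|_{H^k},\qquad0\le k\le2,\quad r'=\max(2,r-2)<r .
$$
Under \eqref{boot}, the term $F_1(u)$ therefore creates in stage $j$ a remainder of size $C|\mathcal I_j|^{1-r'/r}=O(N^{-c})$.

In Step 1 we take $V=(1+\varrho)^{r/2}$, and we replace the last term of $\mathsf E$ by minus the integral of $\int_0^\varrho2\tau V(\tau)V'(\tau)\,d\tau$. The bound for $\mathsf E'$ holds with $1+\|u\|_{L^\infty}$ in place of $\|u\|_{L^\infty}$. The bounds for the lower order terms of $\mathsf E$ acquire an additional $O(\|u\|_{H^1}^2)=o(N^{4-2s})$. The rest of the proof is unchanged. Since the nonlinearity is smooth, all Sobolev norms stay finite as long as the $H^2$ norm does.
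\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} M. V. Berry, S. Klein, \emph{Integer, fractional and fractal Talbot effects}, J. Modern Optics 43 (1996), 2139--2164.

\bibitem{BT} J.-M. Bouclet, N. Tzvetkov, \emph{Strichartz estimates for long range perturbations}, Amer. J. Math. 129 (2007), 1565--1609.

\bibitem{Bo} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano, J. Shi, \emph{Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five}, arXiv:2609.23685.

\bibitem{BGT1} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004), 569--605.

\bibitem{BGT2} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Multilinear eigenfunction estimates and global existence for the three dimensional nonlinear Schr\"odinger equations}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 255--301.

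\bibitem{CW} A. Childs, N. Wiebe, \emph{Hamiltonian simulation using linear combinations of unitary operations}, Quantum Inf. Comput. 12 (2012), 901--924.

\bibitem{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.

\bibitem{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{FGH} E. Faou, P. Germain, Z. Hani, \emph{The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 29 (2016), 915--982.

\bibitem{GT} I. Gabitov, S. Turitsyn, \emph{Averaged pulse dynamics in a cascaded transmission system with passive dispersion compensation}, Optics Letters 21 (1996), 327--329.

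\bibitem{GV} J. Ginibre, G. Velo, \emph{The global Cauchy problem for the nonlinear Schr\"odinger equation revisited}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985), 309--327.

\bibitem{Gr} L. Grover, \emph{Quantum mechanics helps in searching for a needle in a haystack}, Phys. Rev. Lett. 79 (1997), 325--328.

\bibitem{HQ} X. Huang, C. Quinn, \emph{Inhomogeneous Strichartz estimates on manifolds with nonpositive curvature and applications}, arXiv:2607.09085.

\bibitem{Lo} G. L. Long, \emph{Grover algorithm with zero theoretical failure rate}, Phys. Rev. A 64 (2001), 022307.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022), 247--413.

\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds}, Anal. PDE 10 (2017), 1123--1147.

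\bibitem{RS} T. Runst, W. Sickel, \emph{Sobolev spaces of fractional order, Nemytskij operators, and nonlinear partial differential equations}, de Gruyter, 1996.

\bibitem{T1} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. 13 (2003), 1359--1384.

\bibitem{T2} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier--Stokes equation}, J. Amer. Math. Soc. 29 (2016), 601--674.

\bibitem{T3} T. Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system}, Anal. PDE 11 (2018), 383--438.

\end{thebibliography}
\end{document}
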